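\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\AP}{AP}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\coker}{coker}

\title[Generic exponential sums with arbitrary ramification]{Generic exponential sums in one variable with arbitrary ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
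\maketitle
{\bf Abstract. }The generic Newton polygon is found for characters of
finite order on curves with prescribed local monodromy. There is no
condition on the characteristic, on the order of the character, or on
its ramification breaks. A Hasse module detects where the generic
polygon is attained.

\section{Introduction}

Our aim is the generic Newton polygon of exponential sums in one
variable, in every characteristic and for characters of every finite
order.

Fix a prime $p$ and a power $q=p^b$. Let $\Z_q$ be the ring of Witt
vectors of $\F_q$, $\sigma$ its Frobenius, and $\hat a$ the
Teichm\"uller lifting of $a$. The valuation $\ord$ satisfies $\ord p=1$.

Let $X$ be a smooth projective geometrically connected curve of genus
$g$ over $\F_{q^n}$, $S$ a nonempty set of rational points, and
$U=X\setminus S$. Let $\rho:\pi_1(U)\to\overline{\Q}_p^\times$ be a
character of finite order, ramified at each point of $S$. Then
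$$L(s,\rho)=\exp\Big(\sum_{k\geq1}\frac{s^k}{k}\sum_{x\in U(\F_{q^{nk}})}\rho(\mathrm{Frob}_x)\Big)$$
is a polynomial of degree $r=2g-2+\sum_{P\in S}(1+\mathrm{Swan}_P\rho)$.
We regard its $q^n$-adic Newton polygon as a function $\NP_\rho$ on
$[0,r]$. Its slopes lie in $[0,1]$, and it is unchanged by an extension
of the constant field.

In the basic example $U=\mathbb{G}_m$ and
$\rho(\mathrm{Frob}_x)=\psi(\Tr f(x))$, where $\psi$ has order $p$ and
$f$ is a Laurent polynomial whose extreme exponents $-e$ and $d$ are
prime to $p$. Put
$$p_{[0,d]}(k)=\frac1{p-1}\sum_{i=1}^k\Big\lceil\frac{pi-k}{d}\Big\rceil.$$
Following work of Zhu \cite{Zh}, Blache and F\'erard \cite{BF} showed
that this is the generic polygon for polynomials of degree $d$ when
$p\geq3d$. Our starting point is the version with two poles.

\begin{theorem}[Liu--Niu \cite{LN}]\label{LN}
Let $p\geq3\,\mathrm{lcm}(d,e)$. At an integer $0<k<d+e$, the generic
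Newton polygon of $[-e,d]$ is the minimum of $p_{[0,e]}(i)+p_{[0,d]}(j)$
over the pairs with $i+j+1=k$, $0\leq i<e$, $0\leq j<d$ and
$-\frac1e\leq\frac ie-\frac jd\leq\frac1d$.
\end{theorem}

Liu and Niu asked for an extension to twisted sums and to rational
functions. For large $p$, sums of $p$-power order attached to
Teichm\"uller liftings were treated in \cite{LLN}, and Moore and Zhu
\cite{MZ} reached the range $p>2\,\mathrm{lcm}(d,e)$. Twisted sums were
studied, again for large $p$, in \cite{BF2,BFZ,LN2}. For small $p$ the
first vertex is known for polynomials \cite{SZ,Bl1}. Blache \cite{Bl2},
extending work of Bouw \cite{Bo}, recently settled the case of
multiplicative sums on the line. On general curves, Kramer-Miller
\cite{KM} proved a Hodge bound, Booher and Pries \cite{BP} constructed
Artin--Schreier covers with low polygons, and Kramer-Miller and Upton
\cite{KU} showed that, over an ordinary curve, contact with the Hodge
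polygon is a local question.

We treat all characters of finite order together. Fix a primitive
$p^m$-th root of unity $\zeta$, $m\geq1$. A \emph{local type} is a pair
$(\kappa,f)$ with $\kappa\in\frac1{q-1}\Z/\Z$ and $f\in x\Z_q[x]$. It
defines the character of $\pi_1(\mathbb{G}_m)$ whose value at the
Frobenius of $x\in\F_{q^k}^\times$ is
$$\hat x^{-(q^k-1)\kappa}\,\zeta^{\Tr f(\hat x)}.$$
We require this character to be ramified at $\infty$. From now on we fix
$g$, the index set $S$, and local types $(\kappa_P,f_P)$, $P\in S$, with
$\sum\kappa_P=0$.

\begin{definition}
Let $1/x_P$ be a local parameter at each $P\in S$. A character $\rho$ of
order dividing $p^m(q-1)$ is \emph{of the given type} on $(X,(x_P))$ if,
under $x_P=x$, its restriction to the inertia group at $P$ is that of
the character $(\kappa_P,f_P)$ at $\infty$.
\end{definition}

By Kummer and Artin--Schreier--Witt theory, every $\rho$ as above is of
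some type, for suitable $q$ and $m$. Conversely, after an extension of
constants every $(X,(x_P))$ carries a character of the given type,
because $\sum\kappa_P=0$ and $H^2(X_{\bar\F_p},\Z/p^m)=0$. A property
holds for \emph{generic} $(X,(x_P))$ if, for some $\ell$, it holds over
a dense open subset of the moduli space of $S$-pointed curves with
$\ell$-jets of parameters.

Let $(\kappa,f)$ be a local type. For $t\in\Z$, let $\kappa_t\in(0,1]$
represent $p^{-t}\kappa$. Let $E(x)=\sum\theta_kx^k$ be the Artin--Hasse
series, and define $\pi_l$ by $E(\pi_l)=\zeta^{p^{m-l}}$. Write
$f\equiv\sum_{l<m}\sum_ip^l\hat a_{l,i}x^i\pmod{p^m}$ and, as in
\cite{LW},
$$E_f(x)=\prod_{l,i}E(\pi_{m-l}\hat a_{l,i}x^i)=\sum_{k\in\Z}\gamma_kx^k.$$
We let $\sigma$ fix $\zeta$. A \emph{weight} is a vector
$\lambda=(\lambda_t)_{t\in\Z/b}$ of rational numbers in $[0,1]$ whose
mean $\bar\lambda$ is neither $0$ nor $1$.

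\begin{definition}\label{local}
For an integer $D\geq1$, take variables $X_{t,j}$ with $t\in\Z/b$,
$j\in\kappa_t+\Z$, $j\leq D$. Let $A_D$ be the matrix whose rows are the
linear forms
$$s_tX_{t,i}-\sum_j\gamma_{pi-j}^{\sigma^{t-1}}X_{t-1,j}\qquad(t\in\Z/b,\ i\in\kappa_t+\Z,\ -D<i\leq D),$$
the $s_t$ being indeterminates. Let $\cE_D(\lambda)$ be the minimum of
$$\ord c+\sum_t(\nu_t-D)\lambda_t$$
over the monomials $c\prod s_t^{\nu_t}$ of the maximal minors of $A_D$.
\end{definition}

We shall see that, for each weight, $\cE_D(\lambda)$ is constant for
large $D$. Denote this constant by $\cE(\lambda)$, and by
$\cE_P(\lambda)$ for the type at $P$. Put
$$h_t=g-1+\sum_{P\in S}\kappa_{P,t}.$$

\begin{definition}
The arithmetic polygon of the given type is the function
$$\AP(k)=\frac1b\sup_\lambda\Big(\sum_{P\in S}\cE_P(\lambda)+\sum_{t\in\Z/b}(k-h_t)\lambda_t\Big),\qquad0\leq k\leq r,$$
where $\lambda$ runs over all weights.
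\end{definition}

Here is the main result.

\begin{theorem}\label{main}
Let $p$ be any prime. Every character $\rho$ of the given type satisfies
$\NP_\rho\geq\AP$. If $(X,(x_P))$ is generic, then $\NP_\rho=\AP$.
\end{theorem}

In Theorem \ref{LN} the two poles contribute independently. This remains
true for arbitrary wild ramification.

\begin{corollary}\label{concat}
Suppose that all $\kappa_P$ vanish. The generic slopes are $0$ and $1$,
each $g-1+|S|$ times, together with, for each $P$, the generic slopes on
$\mathbb{A}^1$ for the type $(0,f_P)$.

In particular, for characters of $p$-power order on $\mathbb{G}_m$ with
any prescribed ramification breaks at $0$ and $\infty$, the generic
slopes are $0$, $1$, and the generic slopes on $\mathbb{A}^1$ for the two
sequences of breaks.
\end{corollary}

For monomials we evaluate $\cE$ in closed form. Let $p\nmid d$ and
$I_t=(0,d]\cap(\kappa_t+\Z)$. For $i\in I_t$ write $pi=a_id+i'$ with
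$a_i\in\Z$ and $i'\in I_{t-1}$. For a family $\mu=(\mu_i)$ of nonnegative
integers indexed by the disjoint union of the $I_t$, $t\in\Z/b$, put
$$c(\mu)=\sum_i\sum_{k\geq1}\max\{0,\ a_i+p\mu_i-\mu_{i'}-k(p-1)\}.$$

\begin{theorem}\label{explicit}
If $f=0$, then $\cE=0$. If $f=p^{m-l}x^d$ with $1\leq l\leq m$ and
$p\nmid d$, then
$$\cE(\lambda)=\min_\mu\Big(\frac{c(\mu)}{p^{l-1}(p-1)}-\sum_{t\in\Z/b}\lambda_t\sum_{i\in I_t}\mu_i\Big).$$
\end{theorem}

A function with a pole of order $d$ prime to $p$ equals $x_P^d$ for a
suitable parameter. So the case $m=1$ gives the generic polygon of the
sums $\sum\chi(h(x))\psi(f(x))$, with $f$ and $h$ rational functions, for
every $p$. This answers the question of Liu and Niu. We recover the
polygons $p_{[0,d]}$ at the end of Section 6. For types which are not
monomial we have no closed form for $\cE$; it must be computed from
Definition \ref{local}.

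The proof compares a global Dwork operator with local ones, an idea
taken from \cite{KM,KU}. The difference between the two polygons turns
out to be the length of a module (Theorem \ref{identity}). Its reduction
is built from locally exact differentials, as in Raynaud's treatment of
ordinarity \cite{Ra}. We show that it vanishes generically by
differentiating along deformations which preserve the local monodromy.
Arguments of this kind are used in Hodge theory, for instance by
Landesman and Litt \cite{LL}.

\section{The arithmetic polygon}

This section is local. We interpret $\cE_D$ as a length, and then prove
Theorem \ref{explicit}.

Fix a weight $\lambda$. Choose a finite totally ramified extension $\cO$
of $\Z_q[\zeta]$, with uniformizer $\varpi$, such that
$\lambda_t=\ord\alpha_t$ for powers $\alpha_t$ of $\varpi$. Put$\beta_t=p/\alpha_t$. A bar denotes reduction modulo $\varpi$. Then
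$\bar\alpha_t\bar\beta_t=0$, some $\bar\alpha_t$ vanishes, and some
$\bar\beta_t$ vanishes. Let $R$ be the completion of $\cO[u]_{(\varpi)}$,
with $u$ a variable. Lengths are normalized by $\len(R/a)=\ord a$.

Let $V_t$ be the direct sum over $P\in S$ of the modules of series
$\sum c_ix^i$, with $i\in\kappa_{P,t}+\Z$, $c_i\in R$, and $c_i\to0$ as
$i\to+\infty$. We call $t$ the \emph{level}. Put
$V=V_0\oplus\dots\oplus V_{b-1}$, and identify a series at level $t+b$
with $u$ times the same series at level $t$. Superscripts, as in
$V^{\leq D}$ or $\xi^{>D}$, restrict the exponents. Let
$\psi_p(\sum c_ix^i)=\sum c_{pi}x^i$. On the component at $P$, with
$f=f_P$, define
$$\Psi:V_t\to V_{t+1},\ \xi\mapsto\psi_p(E_f^{\sigma^t}\xi),\qquad
\Phi:V_{t+1}\to V_t,\ \xi\mapsto\xi(x^p)/E_f^{\sigma^t}.$$
Thus $\Psi\Phi=1$. Let $\alpha,\beta$ act on $V_t$ as $\alpha_t,\beta_t$,
and put
$$T=\alpha-\Psi,\qquad T_D:V^{\leq D}\to V^{\leq D},\ \xi\mapsto(T\xi)^{\leq D}.$$
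Let $B(\epsilon,D)\subset V$ be defined by $\ord c_i\geq\epsilon(i-D)$. A
series is \emph{overconvergent} if it lies in some $B(\epsilon,D)$ with
$\epsilon>0$. Let $K$ be the module of overconvergent elements of
$\ker T$. Fix $\epsilon_0>0$ such that the coefficient of $x^k$ in each
$E_{f_P}^{\pm1}$ has order at least $\epsilon_0k$.

\begin{lemma}\label{loc}
\begin{enumerate}
\item Let $\epsilon>0$. For large $D$, the module $\coker T_D$ is killed
by the elements of order $\geq\epsilon D$, and
$$\len\coker T_D=\sum_P\cE_{P,D}(\lambda)+D|S|\sum_t\lambda_t.$$
\item There is a $D_0$ such that $K\subset B(\epsilon_0,D_0)$, and
$\bar K$ contains every element of $\ker\bar T$ with exponents
$\leq-D_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon\leq\epsilon_0$ and $B_\epsilon=B(\epsilon,0)$. Since
$\Psi B_\epsilon\subset B_{p\epsilon}$, the operator $\Psi$ is completely
continuous on $B_\epsilon^{>0}[1/p]$. The Fredholm determinant of
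$1-\alpha^{-1}\Psi$ there is an entire series in $u$ with constant term
$1$, so it is nonzero in $R[1/p]$. Hence $T$ has a bounded inverse on
$B_\epsilon^{>0}[1/p]$, by \cite{Se}.

On $V$, the operator $T$ has the right inverse
$Q=-\sum_{j\geq0}(\Phi\alpha)^j\Phi$. Therefore
$$Q'\eta=(Q\eta)^{\leq0}+T^{-1}\big(\eta-T((Q\eta)^{\leq0})\big)$$
is a right inverse of $T$ on $B_\epsilon[1/p]$; the argument of $T^{-1}$
has only positive exponents. We have
$Q'B_\epsilon\subset p^{-C}B_\epsilon$ for some integer $C=C(\epsilon)$.
By the bound on $E_{f_P}^{\pm1}$, the maps $T$ and
$\eta\mapsto(Q\eta)^{\leq0}$ are continuous for the topology defined by
the modules $N_D=V^{\leq-D}+p^DB_{\epsilon_0}$. It follows that
$Q'N_D\subset B_{\epsilon_0}$ for large $D$.

(1) Let $a\in\cO$ have the least order $\geq\epsilon D+C$. For
$\eta\in V^{\leq D}$ we have $\xi=Q'(a\eta)\in B_\epsilon$. As
$\alpha\xi^{>D}=(\Psi\xi)^{>D}$, the coefficients of $\xi^{>D}$ have
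order at least $p\epsilon D-1$, which exceeds $\ord a$ for large $D$.
Thus $T_D\xi^{\leq D}\equiv a\eta\pmod{a\varpi}$. By completeness, $a$
kills $\coker T_D$. Since $\epsilon$ may be taken arbitrarily small, the
first claim follows.

If $\eta\in V^{\leq-D}$, then $\xi=Q'\eta\in B_{\epsilon_0}$. So
$T_D\xi^{\leq D}-\eta$ has order at least $\epsilon_0D$, and $\eta$ lies
in the image of $T_D$. Hence $\coker T_D$ is presented by the rows with
$-D<i\leq D$, and its length at $P$ is the least order of a maximal
minor. Counting columns at each level shows that the differences
$\nu_t-\nu_{t+1}$ are the same for all monomials of a given minor of
$A_D$. In the corresponding minor of $T_D$ these monomials therefore
carry distinct powers of $u$, and cannot cancel. This gives the length.

(2) If $\xi\in K$, then $T\xi^{>0}=-T\xi^{\leq0}\in B_{\epsilon_0}^{>0}$.
So $\xi^{>0}\in p^{-C}B_{\epsilon_0}$ with $C$ independent of $\xi$,
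which gives the inclusion. Next let $\xi\in V^{\leq-D_0}$ lift an element
of $\ker\bar T$. For large $D_0$ we have
$Q'(\varpi^{-1}T\xi)\in B_{\epsilon_0}$ by continuity. Then $\xi-Q'T\xi$
lies in $K$ and has the same reduction as $\xi$.
\end{proof}

\begin{lemma}\label{unit}
If $0\leq a\leq p-2$, then $\det(\theta_{a+pi-j})_{0\leq i,j<k}$ is a
$p$-adic unit. Here $\theta_j=0$ for $j<0$.
\end{lemma}

\begin{proof}
By Dwork's trace formula, the matrix
$(\theta_{a+pi-j}\pi_1^{a+pi-j})_{i,j\geq0}$ has Fredholm determinant
$\prod_{j\geq0}(1-p^j\mathfrak{g}s)$, where $\mathfrak{g}$ is a Gauss sum
over $\F_p$. By Stickelberger's theorem $\ord\mathfrak{g}=a/(p-1)$. So
the coefficient of $s^k$ has order $ka/(p-1)+\binom k2$. All principal
minors of size $k$ other than the initial one have larger order. The
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{explicit}]
Let $f=p^{m-l}x^d$. Then $\gamma_{kd}=\theta_k\pi_l^k$, and the other
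coefficients vanish. We show that $\cE_D(\lambda)$ is the stated minimum,
restricted to the $\mu$ for which $y_i=i+(\mu_i-1)d\leq D$ for all $i$.
Both sides are continuous functions of real $\lambda_t\geq0$. So we may
assume that the $\lambda_t$ are positive and that
$1,\lambda_0,\dots,\lambda_{b-1}$ are linearly independent over $\Q$.

We write rows and columns by their exponents, and call a residue class
modulo $d$ at one level a \emph{chain}. A term of a maximal minor is
given by the set $A$ of rows which contribute a coefficient $\gamma$, and
an injection $\tau$ from $A$ to the columns, with
$\tau(x)\in px-d\Z_{\geq0}$. Call the rows outside $A$ \emph{holes}. No
$\tau(x)$ is a hole. The number attached to the term in Definition
\ref{local} is at least
\begin{equation}\label{value}
\ord\pi_l\sum_{x\in A}\frac{px-\tau(x)}d+\sum_{\text{holes }(t,w)}\lambda_t-D\sum_t\lambda_t.
\end{equation}

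Let $(A,\tau)$ minimize \eqref{value}. Call a hole \emph{bad} if it is
$\leq0$ or lies below an element of $A$ in its chain. Suppose that $w$ is
bad. No $x\in A$ above $w$ in its chain has $\tau(x)\leq pw$. Otherwise
we could replace $x$ by $w$, as a row and as a column, and lower
\eqref{value} by at least $(p-1)(x-w)\ord\pi_l/d$. Hence
$pw\notin\tau(A)$. So $pw$ is a hole, since otherwise we could add $w$ to
$A$ with $\tau(w)=pw$. It is bad, being $\leq0$ or below some
$\tau(x)\in A$. Thus all $p^jw$ are holes, which forces $w=0$. But then
we could add all rows of exponent $0$ to $A$. So there is no bad hole.

Therefore $A$ meets the chain of $i$ in the rows $\leq y_i$, for some
$\mu$. For this $A$ an optimal injection is
$$\tau(y_i-kd)=\min\{y_{i'}-kd,\ p(y_i-kd)\},\qquad k\geq0,$$
because the right side bounds the $(k+1)$-st largest column that can be
used. Its contribution to the first sum in \eqref{value} is
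$$\sum_{k\geq0}\max\{0,n_i-k(p-1)\},\qquad
n_i=\frac{py_i-y_{i'}}d=a_i+p\mu_i-\mu_{i'}-(p-1).$$
Here the terms with $y_i-kd\leq-D$ vanish, since $y_i\leq D$ and
$y_{i'}>-d$. So the minimum of \eqref{value} is the restricted minimum in
question.

It remains to exclude cancellation. A convex function of
$p\mu_i-\mu_{i'}$ is submodular. Hence, with $\vee$ and $\wedge$ denoting
the termwise maximum and minimum,
\begin{equation}\label{submod}
c(\mu\vee\mu')+c(\mu\wedge\mu')\leq c(\mu)+c(\mu').
\end{equation}
So the minimizing $\mu$ are closed under $\vee$. By linear independence
they all have the same sums $\sum_{i\in I_t}\mu_i$. Thus there is only
one. Take the minor whose columns are $\tau(A)$ and the holes. Its terms
which minimize \eqref{value} all come from
$\det(\gamma_{px-y})_{x\in A,\,y\in\tau(A)}$. On each chain this matrix
is block triangular. The rows with $n_i-k(p-1)<0$ give diagonal entries
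$1$. The other rows give a power of $\pi_l$ times a determinant as in
Lemma \ref{unit}. So the minimum of \eqref{value} is attained.

If $f=0$, then $\tau(x)=px$, and $A$ has no positive element. The unique
best choice of $A$ is the set of rows $\leq0$, and it gives $\cE_D=0$.
\end{proof}

\section{Hasse module}

In this section we work in characteristic $p$. We define a module which
takes the place of the Hasse polynomial, and show that it is generically
torsion.

Let $\Bbbk\supset\F_q$ be a perfect field. A \emph{framed curve} over
$\Bbbk$ consists of $(X,(x_P))$ and a $\mu_{q-1}$-torsor on $U$,
identified at each $P$ with $w^{q-1}=x_P^{(q-1)\kappa_{P,0}}$. Take the
functions on the torsor which transform like $w^{p^{-t}}$, the exponent
being read modulo $q-1$. Expand them at all $P\in S$, and raise the
coefficients to the power $p^t$. This gives a space $\bar M_t$ of
families of Laurent series in $1/x$, with exponents in $\kappa_{P,t}+\Z$.
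Differential forms, divided by $dx/x$, give a space $\bar W_t$ in the
same way. With $\nabla=x\,d/dx$, the Cartier sequence of the affine
torsor reads
\begin{equation}\label{cartier}
0\to\bar M_{t+1}\xrightarrow{x\mapsto x^p}\bar M_t\xrightarrow{\ \nabla\ }\bar W_t\xrightarrow{\ \psi_p\ }\bar W_{t+1}\to0.
\end{equation}
A series is called \emph{exact} if it is killed by $\psi_p$.

Let $\cZ$ be the space of finitely supported sequences $(\xi_t)_{t\in\Z}$
of such families of Laurent series over $\Bbbk$, subject to
$\psi_p\xi_{t-1}=\bar\alpha_t\xi_t$. We define two subspaces.

By Lemma \ref{loc}(2), $\bar K$ is cut out in
$\ker\bar T\cap\bar V^{\leq D_0}$ by finitely many linear equations over
$\F_q[u]$, involving only exponents $>-D_0$. Let $\cK\subset\cZ$ be
defined by the same conditions, with $u$ the shift by $b$ levels. It does
not depend on the framed curve.

Let $\cG\subset\cZ$ consist of the sequences
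$$[\omega,F]=\omega+\sum_{j\geq1}\nabla(\bar\beta\psi_p)^jF.$$
Here $\omega\in\cZ$ has $\omega_t\in\bar W_t$, and $F$ is a finitely
supported sequence with $F_t\in\bar M_t$ and $\nabla F_t=\omega_t$
whenever $\bar\beta_{t+1}\neq0$. For $F\in\bar M_{t+1}$ and
$\bar\beta_{t+1}\neq0$ we have
$[0,F(x^p)]=\bar\beta_{t+1}[\nabla F,F]$. So, by \eqref{cartier}, we may
always \emph{normalize} $F_t$ to be the image of $\omega_t$ under a
chosen linear section of $\nabla$.

Let $\varphi$ shift by $b$ levels and raise coefficients to the power
$q$. Then $\cZ,\cK,\cG$ are modules over the twisted Laurent polynomial
ring $\Bbbk[\varphi^{\pm1}]$. Rank and torsion refer to this Ore domain.
Ranks are unchanged by extension of $\Bbbk$.

\begin{definition}
The Hasse module of the framed curve, for the weight $\lambda$, is
$H=\cZ/(\cG+\cK)$.
\end{definition}

Call a subset $I\subset\Z/b$ \emph{admissible} if
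$$\bar\alpha_t\neq0,\ t-1\in I\ \Rightarrow\ t\in I,\qquad
\bar\beta_t\neq0,\ t\in I\ \Rightarrow\ t-1\in I.$$
A subscript $I$ denotes projection to the levels whose class lies in $I$.
Put $H_I=\cZ_I/(\cG_I+\cK_I)$ and
$$\iota(I)=\mathrm{rank}\,H_I-\mathrm{rank}\,(\cG_I\cap\cK_I).$$
For admissible $I$, the projection of $[\omega,F]$ depends only on the
$\omega_t,F_t$ with $t\in I$. Moreover, by \eqref{cartier}, such
components extend to a pair $(\omega,F)$ as soon as they satisfy the
conditions imposed on $\psi_p\omega_t$ and $\nabla F_t$ for $t\in I$.

\begin{theorem}\label{hasse}
The numbers $\iota(I)$, for admissible $I$, do not depend on the framed
curve. If they are all $\leq0$, then $H$ is torsion for generic
$(X,(x_P))$.
\end{theorem}

We deduce this from two lemmas.

\begin{lemma}\label{index}
For admissible $I$, the two ranks in $\iota(I)$ are finite, and
$\iota(I)$ does not depend on the framed curve. There is a finite subset
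of $\cZ$, defined over $\F_q$, which generates $H$ for every framed
curve.
\end{lemma}

\begin{proof}
The implications defining admissibility form no cycle, since
$0<\bar\lambda<1$. So a nonempty admissible $I$ has an element $t$ such
that $I'=I\setminus\{t\}$ is admissible. The kernel of
$\cZ_I\to\cZ_{I'}$ consists of all sequences of exact series at the
levels $t+b\Z$. The kernel of $\cG_I\to\cG_{I'}$ is
$\bigoplus_j\nabla\bar M_{t+jb}$. For large $D$, the kernel of
$\cK_I\to\cK_{I'}$ lies between the exact sequences with exponents
$\leq-D$ and those with exponents $\leq D$.

Take $D$ large also in terms of $p$, $g$ and $|S|$. By Riemann--Roch,
every exact series at level $t$ is congruent modulo $\nabla\bar M_t$ to
one with exponents $\leq D$. Also the space
$$(\nabla\bar M_t)^{\leq D}\cong\bar M_t^{\leq D}/\bar M_{t+1}^{\leq D/p}$$
has a dimension which depends only on the type. So the kernels contribute
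finite ranks, and $\iota(I)-\iota(I')$ is independent of the curve. Their
contribution to $H_I$ is generated by the $\nabla x^i$ with $|i|\leq D$.
The lemma follows by induction on $I$.
\end{proof}

Take the generic point of a versal family of $S$-pointed curves of genus
$g$ over $\bar\F_p$, with local parameters $z_P$. Adjoin indeterminates
$c_{P,i}$, and put $1/x_P=\sum_{i\geq1}c_{P,i}z_P^i$. Let $\Bbbk_0$ be a
separable closure of the resulting field, and $\Bbbk$ its perfection. The
framed curves on this $(X,(x_P))$ are defined over $\Bbbk_0$. We call
them \emph{universal}.

\begin{lemma}\label{ks}
Take a universal framed curve, and an admissible $I$ with
$\cG_I\cap\cK_I\neq0$. Then there is an admissible $I'\subsetneq I$ such
that $H_I\to H_{I'}$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\xi=[\omega,F]_I\neq0$ lie in $\cK_I$, with $F$ normalized. Let $t$
be the lowest level in $I$ at which $\omega$ is nonzero. Then $t$ is also
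the lowest level of $\xi$, and $\xi_t=\omega_t$. The conditions on
$(\omega,F)$ are linear and defined over $\Bbbk_t=\Bbbk_0^{p^t}$. So we
may assume that $\omega$ and $F$ are defined over $\Bbbk_t$.

Let $\partial$ be a derivation of the coordinate ring of the $p^t$-th
Frobenius twist of $U$ which preserves $\Bbbk_t$. It extends to the
torsor, and acts on forms by the Lie derivative. Let $\partial_0$ act on
series by applying $\partial$ to the coefficients, and put
$v=(\partial x_P/x_P)_P$. Then
$$\partial F_t=\partial_0F_t+v\nabla F_t,\qquad
\partial\omega_t=\partial_0\omega_t+\nabla(v\omega_t).$$
Every family $v$ of Laurent series over $\Bbbk_t$ occurs. Indeed, the
class of $v\,x\,d/dx$ in $H^1(X,T_X(-S))$ is the Kodaira--Spencer class,
which is arbitrary by versality. We may add any vector field on $U$ to
$\partial$. Finally, the choice of the derivatives of the $c_{P,i}^{p^t}$
adds arbitrary local vector fields vanishing at $S$.

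At levels $t'>t$, the spaces $\bar M_{t'}$ and $\bar W_{t'}$ are defined
over $\Bbbk_t^p$, so $\partial_0$ preserves them. Apply $\partial$ to
$(\omega,F)$ at level $t$, and $\partial_0$ at the higher levels. Since
$\psi_p\nabla=0$, this yields an element of $\cG_I$. On the other hand
$\partial_0\xi\in\cK_I$, because $\cK$ is defined over $\F_q$. The
difference is the projection to $I$ of
\begin{equation}\label{move}
\sum_{j\geq0}\nabla(\bar\beta\psi_p)^j(v\omega_t),
\end{equation}
which therefore lies in $\cG_I+\cK_I$.

The expansion of the global form $\omega_t$ is nonzero at every $P$.
Hence $v\omega_t$ is an arbitrary family of series at level $t$. Let
$l\geq0$ be maximal with $\bar\beta_{t+1}\cdots\bar\beta_{t+l}\neq0$, and
let $J$ be the set of classes of $t,\dots,t+l$. Take
$v\omega_t=\eta(x^{p^j})$ with $j\leq l$ and $\psi_p\eta=0$. Then
\eqref{move} is a nonzero constant times $\nabla\eta$ at level $t+j$.
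Applying $\Bbbk[\varphi^{\pm1}]$, and using Lemma \ref{loc}(2) for the
very negative exponents, we see that $\cG_I+\cK_I$ contains all exact
series at the levels in $I\cap J$.

There is no $t'\in J$ with $\bar\alpha_{t'}\neq0$ and $t'-1\in I$. Such a
$t'$ would be the class of $t$, and then $\psi_p\xi_{t-1}=\xi_t\neq0$,
against the choice of $t$. Together with the maximality of $l$, this
shows that $I'=I\setminus J$ is admissible. It also shows that all
components of an element of $\ker(\cZ_I\to\cZ_{I'})$ are exact. So this
kernel lies in $\cG_I+\cK_I$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hasse}]
The first assertion is in Lemma \ref{index}. For a universal framed
curve, start from $\Z/b$ and apply Lemma \ref{ks} repeatedly. We reach an
admissible $I$, possibly empty, with $H\cong H_I$ and $\cG_I\cap\cK_I=0$.
Then $\mathrm{rank}\,H=\iota(I)\leq0$.

So each of the finitely many generators in Lemma \ref{index} is sent into
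$\cG+\cK$ by a nonzero element of $\Bbbk[\varphi]$. These relations
involve finitely many functions and forms. By Lemma \ref{loc}(2), they
involve only finitely many coefficients of their expansions. Hence they
specialize over a dense open subset of the moduli space of curves with
$\ell$-jets, for some $\ell$. The torsors with their local
identifications form a finite \'etale cover of that space, so the
specializations account for all framed curves over this subset.
\end{proof}

\section{Dwork's $p$-adic analytic method}

In this section we recall the trace formula on a curve; see
\cite{Mo,vdP} for details.

Let $\rho$ be of the given type, with all data defined over $\F_{q^n}$.
Enlarging $n$, we assume that $\rho$ agrees with $(\kappa_P,f_P)$ on the
whole decomposition group at $P$. Replace $\cO$ by its unramified
extension of degree $n$; this changes no length. Let $R_n\subset R$ be
the completion of $\cO[u^n]_{(\varpi)}$. Then $R$ is free of rank $n$
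over $R_n$. So $V$ is also the direct sum, over the levels $0\leq t<bn$,
of the modules of series with coefficients in $R_n$.

Lift $X$, $S$ and the $x_P$ to $\Z_{q^n}$. Lift the cyclic \'etale cover
of $U$ defined by $\rho$, and the Frobenius, to the weak completion.
Twist by $\sigma^t$, complete, and extend scalars to $R_n$. Let $M_t$ and
$W_t$ be the $\rho$-eigenspaces in the functions and in the $1$-forms of
this cover. A dagger denotes the overconvergent part. We have the
differential $\nabla:M_t\to W_t$, and the linear Frobenius pull-back
$\phi$ from level $t+1$ to level $t$. Put
$$\Psi^0=p^{-1}\Tr_\phi:M_t\to M_{t+1},\qquad\Psi^1=\Tr_\phi:W_t\to W_{t+1}.$$
These operators are integral, and
$$\Psi^0\phi=1,\qquad\Psi^1\phi=p,\qquad\Psi^1\nabla=p\nabla\Psi^0.$$

\begin{theorem}[Monsky \cite{Mo}]\label{trace}
We have
$$L(s,\rho)=\frac{\det(1-s(\Psi^1)^{bn}\mid W_0^\dagger[1/p])}{\det(1-s(p\Psi^0)^{bn}\mid M_0^\dagger[1/p])}.$$
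\end{theorem}

All these operators extend to the completed modules at $P$. There we have
a second Frobenius lifting $x_P\mapsto x_P^p$. A unit-root Frobenius
module is determined by its Galois representation \cite[4.1.1]{Ka}. So
the local modules have bases in which the second lifting acts as $\Phi$
on functions, and as $p\Phi$ on forms divided by $dx/x$. These bases are
overconvergent. Indeed, if $y^\sigma(x^p)=a(x)y(x)$ with $a$
overconvergent, a comparison of pole orders modulo $p^j$ shows that $y$
is overconvergent.

In these bases $\nabla=x\,d/dx+\eta_t$, where
$$\eta_t=x\frac d{dx}\log E_{f_P}^{\sigma^t}+p\,\eta_{t+1}(x^p)$$
is overconvergent and divisible by $\varpi$. We have
$\Psi\nabla=p\nabla\Psi$. The operator $\nabla$ is injective on $V$,
because $\rho$ is ramified at each $P$.

Expansion at $S$ embeds $W=\bigoplus_{0\leq t<bn}W_t$ in $V$ as a
saturated $R_n$-submodule. A form is overconvergent exactly when its
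expansions are. The prime-to-$p$ part of $\rho$ defines a framed curve.
The reductions of $M_t$ and $W_t$ are its spaces $\bar M_t$ and
$\bar W_t$, with scalars extended to $\F_{q^n}(u^n)$. The elements of
$\bar W_t$ with exponents $\leq0$ are the sections of a line bundle of
degree $2g-2+\sum_P\kappa_{P,t}>2g-2$. So Riemann--Roch and completeness
give
\begin{equation}\label{RR}
V=W+V^{\leq0},\qquad W_t\cap V^{\leq0}\cong R_n^{h_t}.
\end{equation}

\section{Elementary estimates}

In this section we compare $T$ with the global operator
$T'=\alpha-\Psi^1$.

Say that an operator on $V$ \emph{has degree $\nu$} if it is given by an
integral matrix $(a_{ij})$, indexed by exponents, with
$\ord a_{ij}\geq c(i-\nu j)-c'$ for some constants $c>0$ and $c'$.
Degrees multiply under composition. The operators $\nabla$, $\Phi$ and
$\Psi$ have degrees $1$, $p$ and $1/p$.

\begin{lemma}\label{homotopy}
The operators $\Psi^0$ and $\Psi^1$ have degree $1/p$. There is an
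operator $\Xi$ of degree $1/p$, raising the level by one, such that
$$\Psi^1-\Psi=p\nabla\Xi,\qquad\Xi\nabla=\Psi^0-\Psi.$$
\end{lemma}

\begin{proof}
Write $\phi(x)=x^p(1+pw)$, with $w$ overconvergent. Traces preserve
residues. So the $(i,j)$ entry of $\Psi^0$ or $\Psi^1$ is the coefficient
of $x^{pi-j}$ in the product of $(1+pw)^{-i}$ with a fixed overconvergent
series. These products are overconvergent uniformly in $i\in\Z_p$, which
gives the first claim.

Conjugation by $E_{f_P}^{\sigma^t}$ turns $1-\Phi\Psi$ into the
projection onto the exponents prime to $p$. It turns $\nabla$ into
$x\,d/dx+p\,\eta_{t+1}(x^p)$, which a geometric series inverts on these
exponents. Hence $1-\Phi\Psi=\nabla J$ with $J$ of degree $1$.

On forms, Taylor's formula gives $p^{-1}\phi-\Phi=\nabla J'$, where
$$J'\xi=\sum_{j\geq1}\frac{p^{j-1}}{j!}(x^pw)^j\,\Phi\big((x^{-1}\nabla)^{j-1}(x^{-1}\xi)\big).$$
The numbers $p^{j-1}/j!$ are $p$-adic integers, and
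$(x^{-1}\nabla)^p\equiv0\pmod\varpi$. So the order of the $j$-th term
grows linearly in $j$. That term is a product of $\Phi$ and of $O(j)$
operators of degree $1$ from a fixed finite set. Hence $J'$ has degree
$p$.

Now
$$\Psi^1-\Psi=\Psi^1(1-p^{-1}\phi\Psi)=\Psi^1\nabla(J-J'\Psi)=p\nabla\Xi,$$
with $\Xi=\Psi^0(J-J'\Psi)$. Composing with $\nabla$ gives
$\nabla\Xi\nabla=\nabla(\Psi^0-\Psi)$, and $\nabla$ is injective.
\end{proof}

Define
$$\Theta=1-\sum_{j\geq0}\nabla(\beta\Psi)^j\beta\,\Xi.$$
Since $T\nabla=\alpha\nabla(1-\beta\Psi)$, we have
$T\Theta=T-p\nabla\Xi=T'$.

\begin{lemma}\label{lattice}
Let $\epsilon>0$ be small and then $D$ large. Put $B=B(\epsilon,D)$ and
$B'=B^{\leq D}\oplus\alpha B^{>D}$. Then $\Theta$ is an automorphism of
$V$ and of $B$, both $T$ and $T'$ map $B$ into $B'$, and
$$B'/T'B=B'/TB\cong\coker T_D.$$
\end{lemma}

\begin{proof}
Let $A$ have degree $1/p$. For small $\epsilon$, its entries satisfy
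$\ord a_{ij}\geq\epsilon(pi-j-c'')$ with a constant $c''$. So for
$\xi\in B$, the $i$-th coefficient of $A\xi$ has order at least
$$\epsilon(i-D)+\epsilon((p-1)i-c'').$$
Thus $AB\subset B$ for large $D$, and $(AB)^{>D}\subset aB$ with
$\ord a\geq\epsilon D/2$.

This applies to $\Psi,\Psi^1,\Xi,\nabla\Psi$ and $\nabla\Xi$. So $\Theta$
preserves $B$, and $T,T'$ map $B$ into $B'$. As $\prod\beta_t$ is not a
unit, $(\Theta-1)^b$ is divisible by $\varpi$ on $V$ and on $B$. Hence
$\Theta$ is invertible on both.

Write $T:B\to B'$ in blocks, according to the exponents $\leq D$ and
$>D$. The second diagonal block is an isomorphism. Its Schur complement
is congruent to $T_D$ modulo an element of order at least
$\epsilon D/2-1$. By Lemma \ref{loc}(1) and completeness, it has the same
image as $T_D$.
\end{proof}

\section{Generic polygon}

In this section we prove Theorem \ref{main}. It will follow from the next
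two theorems. Keep the notation of Section 4, and put
$$Z=\ker(T\mid V),\qquad G=\Theta(W\cap\ker T'),\qquad
\delta(\lambda)=\frac1n\len_{R_n}Z/(G+K).$$
Write $\NP_\rho^*(y)=\min_k(\NP_\rho(k)-yk)$.

\begin{theorem}\label{identity}
For each weight, $\cE_{P,D}(\lambda)$ is constant for large $D$. Moreover
$G\cap K=0$, and
$$b\NP_\rho^*(\bar\lambda)=\sum_P\cE_P(\lambda)-\sum_th_t\lambda_t+\delta(\lambda).$$
\end{theorem}

Let $1_I$ be the characteristic function of $I\subset\Z/b$, and put
$$\lambda^I_t=\lambda_t+(1_I(t)-1_I(t-1))\ord\varpi.$$
If $I$ is admissible, then $\lambda^I$ is a weight with mean
$\bar\lambda$.

\begin{theorem}\label{reduction}
We have $\delta(\lambda)=0$ if and only if the Hasse module is torsion.
For admissible $I$,
$$\delta(\lambda)-\delta(\lambda^I)=\iota(I)\ord\varpi.$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{identity}]
Take $B,B'$ as in Lemma \ref{lattice}, with $K\subset B$. The operator
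$\Psi^1$ is completely continuous on $(W\cap B)[1/p]$. As it has degree
$1/p$, its Fredholm determinant there is that on the overconvergent
forms. So $\det(1-\alpha^{-1}\Psi^1)$ is the numerator in Theorem
\ref{trace}, evaluated at $s=u^n/(\alpha_0\cdots\alpha_{b-1})^n$. The
denominator is a unit at this point, since $\bar\lambda<1$. As $\bar u$
is transcendental,
$$\ord\det(1-\alpha^{-1}\Psi^1)=bn\NP_\rho^*(\bar\lambda).$$
In particular $T'$ is injective on $W\cap B$, so $G\cap K=0$. By
\eqref{RR}, the colength of $\alpha(W\cap B)$ in $W\cap B'$ is
$n\sum_t(h_t+D|S|)\lambda_t$. Therefore
$$\frac1n\len_{R_n}\frac{W\cap B'}{T'(W\cap B)}=b\NP_\rho^*(\bar\lambda)+\sum_t(h_t+D|S|)\lambda_t.$$

By \eqref{RR} again, $B/(W\cap B)=B'/(W\cap B')=V/W$. The operator $T'$
is surjective on $V$ and on $W$: a right inverse is given by the formula
for $Q$, with $p^{-1}\phi$ in place of $\Phi$. The snake lemma gives an
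exact sequence
$$\ker(T'\mid B)\to\frac{\ker(T'\mid V)}{\ker(T'\mid W)}\to\frac{W\cap B'}{T'(W\cap B)}\to\frac{B'}{T'B}\to0.$$
The automorphism $\Theta$ identifies the first map with $K\to Z/G$. By
Lemmas \ref{lattice} and \ref{loc}(1), we obtain the stated identity with
$\cE_{P,D}$ in place of $\cE_P$, for all large $D$.

The same computation applies to a single local type, with $W=V^{>0}$,
$T'=T$, $\Theta=1$ and $h_t=0$. It expresses $\cE_D(\lambda)$ by
quantities independent of $D$. This proves the first assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
The modules $Z,G,K$ are saturated in $V$. By the surjectivity of $T$ and
$T'$, we have $\bar Z=\ker\bar T$ and
$\bar G=\bar\Theta(\bar W\cap\ker\bar T)$. Let
$\omega\in\bar W\cap\ker\bar T$. If $\bar\beta_{t+1}\neq0$, then
$\omega_t$ is exact. So $\omega_t=\nabla F_t$ for a unique global $F_t$
with $\Psi^0F_t=0$. Lemma \ref{homotopy} gives $\Xi\omega_t=-\psi_pF_t$
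modulo $\varpi$. Hence $\bar\Theta\omega=[\omega,F]$.

Over $\F_{q^n}$ we have $\varphi^n=u^n$. So the map
$\bar G_I\to\bar Z_I/\bar K_I$ is obtained from $\cG_I\to\cZ_I/\cK_I$ by
extending scalars from $\F_{q^n}[u^{\pm n}]$ to $\F_{q^n}(u^n)$. Under
this extension, a module of rank $j$ over $\F_{q^n}[\varphi^{\pm1}]$
becomes a space of dimension $nj$. Taking $I=\Z/b$, we get the first
assertion from Nakayama's lemma.

Let $\Delta$ be multiplication by $\varpi^{1_I(t)}$ at level $t$. It
identifies the modules $Z,G,K$ for $\lambda^I$ with the intersections of
$\Delta V$ with those for $\lambda$. Indeed, $T\Delta$ and $T'\Delta$ are
the operators for $\lambda^I$, up to a scalar on each level of the
target, and $\Delta^{-1}\Theta\Delta$ is the operator $\Theta$ for
$\lambda^I$. So the complex $G\oplus K\to Z$ for $\lambda^I$ is a
subcomplex of the one for $\lambda$, with quotient
$\bar G_I\oplus\bar K_I\to\bar Z_I$. The second assertion follows by
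taking Euler characteristics.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As the slopes lie in $[0,1]$, we have
$\NP_\rho(k)=\sup_y(\NP_\rho^*(y)+yk)$, with $y$ running over
$\Q\cap(0,1)$. Since $\delta\geq0$, Theorem \ref{identity} gives
$\NP_\rho\geq\AP$.

Fix such a $y$, and choose $\cO$ with $y\in\Z\ord\varpi$. Among the
finitely many weights of mean $y$ with entries in $\Z\ord\varpi$, let
$\lambda$ maximize $\sum_P\cE_P(\lambda)-\sum_th_t\lambda_t$. This choice
depends only on the type. For any character of the given type, Theorem
\ref{identity} shows that $\delta(\lambda)\leq\delta(\lambda^I)$ for all
admissible $I$. So all $\iota(I)$ are $\leq0$, by Theorem
\ref{reduction}. By Theorem \ref{hasse}, the Hasse module is generically
torsion. Thus generically $\delta(\lambda)=0$, and hence
$$\NP_\rho^*(y)+yk\leq\AP(k)\qquad(0\leq k\leq r).$$

Only finitely many polygons $\NP_\rho$ occur, because their slopes are
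slopes of Jacobians of bounded dimension. Each one other than $\AP$
violates the last inequality for some $y$, and is therefore excluded on a
dense open set. On the intersection of these sets $\NP_\rho=\AP$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{concat}]
Each $\cE_P$ is concave, being a limit of minima of affine functions.
When $\kappa_P=0$, applying $\sigma$ to $A_D$ shifts the levels by one.
So $\cE_P$ is invariant under cyclic shifts of $\lambda$. As
$h_t=g-1+|S|$ for all $t$, the maximum over the weights of mean $y$ is
taken at $(y,\dots,y)$. For generic $\rho$ we get
$$\NP_\rho^*(y)=\frac1b\sum_P\cE_P(y,\dots,y)-(g-1+|S|)y.$$
Apply this also to $\mathbb{A}^1$, where $g-1+|S|=0$. A comparison gives
the slopes less than $1$, and the degree $r$ gives the multiplicity of
the slope $1$.

Now prescribe breaks at $0$ and $\infty$. By what we have shown, the
polygon of a character on $\mathbb{G}_m$ lies above the one formed from
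the slopes $0$, $1$ and those of two characters on $\mathbb{A}^1$ with
these breaks. So it lies above the asserted polygon. The latter is
attained if we take as local types two characters on $\mathbb{A}^1$ with
generic polygons, and then take generic parameters.
\end{proof}

We close by returning to the polygons $p_{[0,d]}$. Take $\kappa=0$,
$f=x^d$ and $m=b=1$. Keeping only the terms $k=1$ in $c$ gives
$$c(\mu)\geq c(\mathbf{1})+(p-1)\Big(\sum_i\mu_i-d\Big).$$
Together with \eqref{submod}, this shows that we may replace $\mu$ by
$\mu\wedge\mathbf{1}$ in Theorem \ref{explicit}. We may also take
$\mu_d=0$, since $d'=d$ and $a_d=p-1$. So for every $p\nmid d$, the
generic polygon of $[0,d]$ is the lower convex hull of the points
$$\Big(|A|,\ \frac{c(1_A)}{p-1}\Big),\qquad A\subset\{1,\dots,d-1\}.$$
By Corollary \ref{concat}, that of $[-e,d]$ has the slopes $0$, $1$, and
those of $[0,d]$ and $[0,e]$.

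Furthermore
$$c(1_A)\geq\sum_{i\in A}a_i+\#\{i\in A: i'\notin A\}.$$
For $A=\{1,\dots,k\}$ both sides equal $(p-1)p_{[0,d]}(k)$. If $p>2d$,
exchanging an element of $A$ for a smaller one lowers the sum on the
right by at least $2$, and raises the last term by at most $2$. So the
intervals are optimal. Thus the polygons $p_{[0,d]}$ and $p_{[0,e]}$ of
Theorem \ref{LN} give the generic slopes as soon as $p>2\max(d,e)$.

\begin{thebibliography}{99}
\bibitem{Bl1} R. Blache, \emph{Valuations of exponential sums and Artin-Schreier curves}, arXiv:1502.00969.
\bibitem{Bl2} R. Blache, \emph{Generic ordinarity for abelian coverings of the projective line}, arXiv:2607.21033.
\bibitem{BF} R. Blache and \'E. F\'erard, \emph{Newton stratification for polynomials: the open stratum}, J. Number Theory 123 (2007).
\bibitem{BF2} R. Blache and \'E. F\'erard, \emph{Newton polygons for twisted exponential sums and polynomials $P(x^d)$}, arXiv:math/0702502.
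\bibitem{BFZ} R. Blache, \'E. F\'erard and H. J. Zhu, \emph{Hodge-Stickelberger polygons for $L$-functions of exponential sums of $P(x^s)$}, arXiv:0706.2340.
\bibitem{BP} J. Booher and R. Pries, \emph{Realizing Artin-Schreier covers of curves with minimal Newton polygons in positive characteristic}, arXiv:2003.09027.
\bibitem{Bo} I. Bouw, \emph{The $p$-rank of ramified covers of curves}, Compositio Math. 126 (2001).
\bibitem{Ka} N. M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, in Lecture Notes in Math. 350, Springer, 1973.
\bibitem{KM} J. Kramer-Miller, \emph{$p$-adic estimates of exponential sums on curves}, Algebra Number Theory 15 (2021).
\bibitem{KU} J. Kramer-Miller and J. Upton, \emph{Newton polygons of sums on curves I: local-to-global theorems}, arXiv:2110.08656.
\bibitem{LL} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, arXiv:2202.00039.
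\bibitem{LLN} C. Liu, W. Liu and C. Niu, \emph{Generic $T$-adic exponential sums in one variable}, arXiv:0901.0354.
\bibitem{LN} C. Liu and C. Niu, \emph{Generic exponential sums associated to Laurent polynomials in one variable}, arXiv:0802.0271.
\bibitem{LN2} C. Liu and C. Niu, \emph{Generic twisted $T$-adic exponential sums of polynomials}, arXiv:0911.4213.
\bibitem{LW} C. Liu and D. Wei, \emph{The $L$-functions of Witt coverings}, Math. Z. 255 (2007).
\bibitem{Mo} P. Monsky, \emph{Formal cohomology III: fixed point theorems}, Ann. of Math. 93 (1971).
\bibitem{MZ} R. Moore and H. J. Zhu, \emph{Global and $T$-adic generic loci for elementary abelian $p$-covers of the projective line with two ramification points}, arXiv:2611.02398.
\bibitem{vdP} M. van der Put, \emph{The cohomology of Monsky and Washnitzer}, M\'em. Soc. Math. France 23 (1986).
\bibitem{Ra} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).
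\bibitem{SZ} J. Scholten and H. J. Zhu, \emph{Hyperelliptic curves in characteristic 2}, arXiv:math/0012178.
\bibitem{Se} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES 12 (1962).
\bibitem{Zh} H. J. Zhu, \emph{$p$-adic variation of $L$ functions of one variable exponential sums, I}, Amer. J. Math. 125 (2003).
\end{thebibliography}
\end{document}
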